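\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}:}
\newcommand{\ihead}[1]{\medskip\noindent{\it #1}:}

\begin{document}

\title{Non-perturbative Renormalization of Asymptotically Free Field Theories on Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
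\maketitle

\begin{abstract}
We construct two just renormalizable quantum field theories on Riemannian manifolds, at weak coupling and beyond perturbation theory: massive $\varphi^4_4$ theory with anticommuting $Sp(2N)$ fields, and the massive Gross--Neveu model on spin surfaces. All closed manifolds are covered, as are open manifolds of bounded geometry whose rate of volume growth is small compared to the mass. The bare action has the minimal form, and its coefficients are the same on every manifold. The connected Schwinger functions converge when the cutoff is removed. The limits decay exponentially, define a non-Gaussian theory, and are the Borel sums of their renormalized perturbation series. We also prove reflection positivity of the Gross--Neveu model. This yields a Hamiltonian with a mass gap on static spacetimes and, starting from the sphere, a unitary representation of the covering group of the de Sitter group.
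\end{abstract}

\section{Introduction}

Renormalization on curved spacetime is well understood in perturbation theory. After early work by Bunch [Bun], L\"uscher [L\"u] and others, it was carried out to all orders on globally hyperbolic spacetimes by Brunetti and Fredenhagen [BrFr] and by Hollands and Wald [HoWa]. On Riemannian manifolds, Kopper and M\"uller [KM] treated massive $\varphi^4_4$ theory with Polchinski's flow equation [Pol]. Under a regularity assumption they also showed that the bare action can be taken in minimal form: constant counterterms and one term $\xi R\varphi^2$ suffice.

All these results concern formal power series. One would like to know whether a renormalizable theory which exists in flat space still exists when space is curved, with a local and covariant bare action. This is generally expected; see Witten [Wit], who also stresses how little has been proven. The constructions on curved manifolds known to us concern theories which are superrenormalizable or exactly solvable. Examples are $P(\varphi)_2$ [Dim], [BJM], two-dimensional Yang--Mills theory [Lev], Liouville theory [GRV], and $\varphi^4_3$, which Bailleul, Dang, Ferdinand and T\^o constructed on closed manifolds [BDFT].

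In flat space the standard just renormalizable example is the massive Gross--Neveu model. It was constructed by Gaw\c{e}dzki and Kupiainen [GaKu] and by Feldman, Magnen, Rivasseau and S\'en\'eor [FMRS]; the latter paper includes Borel summability and the Osterwalder--Schrader axioms. Later treatments are [DiRi], [DiYu] and [Du]. Its four-dimensional relative is $\varphi^4_4$ theory with $2N$ anticommuting components, the symplectic fermion model. This has the Feynman graphs of the $O(n)$ model with $n=-2N$. Duch [Du] notes that his method applies to it as well. All of these works use translation invariance.

Here we construct both models on general manifolds. Theorem 1 states that there is one sequence of bare constants, independent of the manifold, for which the Schwinger functions converge on every admissible manifold at small renormalized coupling. Every closed manifold is admissible. The limit is non-Gaussian and is the Borel sum of its perturbation series. In four dimensions the bare action has exactly the minimal form considered in [KM]. Theorem 2 states that the Gross--Neveu model is reflection positive on surfaces with a reflection, which allows the passage to real time on static spacetimes and on de Sitter space. To our knowledge these are the first constructions of just renormalizable, asymptotically free theories on curved manifolds.

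The anticommutativity of the fields is essential. We make no claim about commuting $\varphi^4_4$ fields, whose lattice scaling limits are Gaussian [ADC], nor about positivity of the four-dimensional model. We also require more regularity of the metric than [KM].

Our analytic tools are standard: finite range decompositions obtained from the wave equation [CGT], [Ba], and the tree expansion with Gram bounds [GaKu], [Les], used with norms similar to those of [GMR]. Two further ideas carry the proof.

First, we extract no relevant terms on the manifold. We solve the renormalization problem in flat space, together with its first variation with respect to curvature, and transplant the solution by the exponential map. The result solves the flow equation on the manifold up to an error which decreases with the length scale faster than the flow can amplify it. Convergence then follows as it does for a stable and consistent difference scheme.

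Second, the regularized theory becomes reflection positive if the interaction is removed from a strip, of the width of the cutoff, around the mirror. This device is used for $P(\varphi)_2$ in [DDJ]. In a just renormalizable theory the strip could leave a defect line in the limit. We show that it does not, because the only marginal operator on the line is odd under the discrete chiral transformation.

Section 2 introduces the manifolds, the two models and their propagators. Section 3 contains the action and the flow equation, and Section 4 the estimates for a single step of the flow. In Section 5 we solve the boundary value problem in flat space. Section 6 adds the curvature term and proves consistency. Theorem 1 is proven in Section 7 and Theorem 2 in Section 8. The appendix computes the one-loop coefficient.

\section{The propagator}

Let $M$ be a connected complete Riemannian manifold without boundary, of dimension $2p$. The field $\psi$ is an anticommuting section of a real Euclidean vector bundle $E$. We treat two models side by side.

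\ihead{Model I} $p=2$, $E=M\times\R^{2N}$ with $N\ge2$, $N\neq4$. Here $\Om$ is the standard symplectic matrix and $P=-\Delta$. The internal symmetry group is $Sp(2N)$.

\ihead{Model II} $p=1$, $M$ is a spin surface, and $E$ is the sum of $N\ge3$ copies of its real rank two spinor bundle. Clifford multiplication $\gamma(v)$ is symmetric, with $\gamma(v)^2=|v|^2$. In an oriented orthonormal frame, $\Om=\gamma(e_1)\gamma(e_2)$ and $P=D=\sum_\mu\gamma(e_\mu)\nabla_{e_\mu}$. The operator $D$ is skew-adjoint and anticommutes with $\Om$. The internal symmetry group is $O(N)$.

\medskip
The Euclidean product $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex sections, and we put $(\psi,\psi')=\langle\psi,\Om\psi'\rangle$. We choose units in which the mass is $1$. The free action is $\frac12\int(\psi,(P+1)\psi)$. Its propagator is the skew operator
\begin{equation}
G=(P+1)^{-1}\Om^{-1}=QA^{-1}\Om^{-1},
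\end{equation}
where $A=1-\Delta$, $Q=1$ in Model I, and $A=1-D^2$, $Q=1-D$ in Model II. The field has dimension $p/2$, so that $(\psi,\psi)^2$ is marginal in both models.

\ihead{Definition 1} $M$ is {\it admissible} if its injectivity radius is positive, the curvature tensor $\Rm$ and each of its covariant derivatives are bounded, and $|B(x,r)|\le{\rm const}\cdot e^{r/20}$ for all $x$ and $r$. We call the constants in these conditions the {\it geometric bounds}. $M$ is {\it tame at} $\ell\le1$ if, in the metric $\ell^{-2}g$, the injectivity radius is at least $10$ and $|\nabla^k\Rm|\le10^{-4}$ for $k\le k_0$. Here $k_0$ is a fixed integer, large enough for the elliptic estimates below.

\medskip
Closed manifolds are admissible for every value of the mass. Any manifold of bounded geometry is admissible for a sufficiently large mass. An admissible manifold is tame at all small $\ell$.

Fix a real even Schwartz function $\chi$ with $\chi(0)=1$ and Fourier transform supported in $[-1,1]$. For a large number $L$ put
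\begin{equation}
\ell_j=L^{-j},\qquad \chi_j=\chi(\ell_j\sqrt A),\qquad G_j=\chi_j^2\,G,\qquad \Ga_j=G_j-G_{j-1}.
\end{equation}
The letter $C_0$ denotes constants which depend only on the model and on fixed auxiliary functions such as $\chi$; they depend neither on $L$ nor on $M$. Finitely many of them occur. We fix $L\ge64$ so large that each is at most $\frac14L^{1/2}$. The constants $C$, $c>0$ and $O(\cdot)$ may depend also on $L$ and, in statements about an admissible manifold, on its geometric bounds. They do not depend on the scale index, the cutoff or the coupling.

A {\it leg} is a triple $\om=(y,\alpha,e)$ with $y\in M$, $0\le\alpha\le9$, and $e$ a complex unit vector in $(T_y^*M)^{\otimes\alpha}\otimes E_y$. At scale $\ell$ we set
\begin{equation}
\psi(\om)=\ell^{p/2+\alpha}\langle e,\nabla^\alpha\psi(y)\rangle .
\end{equation}
For a covariance $\Ga$, let $\Ga(\om,\om')$ be the expectation of $\psi(\om)\psi(\om')$. We say that $\Ga$ has {\it Gram constant} $\mathsf g$ if $\Ga(\om,\om')=\langle u_\om,v_{\om'}\rangle$ with Hilbert space vectors of norm at most $\mathsf g$. Squares of Gram constants add when covariances are added. We write $|\Ga|$ for the $C^{30}$ norm of the kernel of $\ell^p\Ga$ in the metric $\ell^{-2}g$.

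\head{Lemma 1} {\it There is $\mathsf g_0\le C_0$ such that the following holds at scale $\ell=\ell_j$.

\noindent
a) Let $M$ be tame at $\ell_{j-1}$. Then $\Ga_j$ has Gram constant $\mathsf g_0$, and $|\Ga_j|\le C$. Its kernel vanishes for $d(y,y')>2\ell_{j-1}$, and depends only on the geometry within this distance of $y$.

\noindent
b) Under the same assumption, a kernel $\Ga'$ of range $4\ell_{j-1}$ has Gram constant $C|\Ga'|^{1/2}$.

\noindent
c) Let $M$ be admissible. For large $j$, $G_j$ has Gram constant $\mathsf g_0+1$, and $G_j(\om,\om')e^{d(y,y')/2}$ is bounded in terms of $j$ and the geometric bounds. If $f$ is supported in $B(y,1)$, then for $\alpha\le9$}
\begin{equation}\label{test}
|\nabla^\alpha Gf(x)|+\ell_j^{-2}\,|\nabla^\alpha(\chi_j-1)Gf(x)|\le C\,\|f\|_{C^{30}}\,e^{-d(x,y)/2}.
\end{equation}

\noindent{\it Proof}: With $\phi(s)=-(\chi^2)'(s)/s$ we have
\begin{equation}\label{slice}
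\Ga_j=\int_{\ell_j}^{\ell_{j-1}}t^2\phi(t\sqrt A)\,Q\,\Om^{-1}\,\frac{dt}t .
\end{equation}
The function $\phi$ is even and Schwartz, with Fourier transform supported in $[-2,2]$. Thus $\phi(t\sqrt A)$ is a superposition of the operators $\cos(s\sqrt A)$, $|s|\le2t$, which propagate with unit speed [CGT]. This proves the statements on range and locality. In the same way $\chi_j$ has range $\ell_j$.

Write the integrand of (\ref{slice}) as $(1+t^2A)^{-6}B_t(1+t^2A)^{-6}$. The spectral theorem gives $\|B_t\|\le C_0t^p$; in Model II we use $Q^*Q=A$. Let $\de_\om$ be the distribution $\psi\mapsto\psi(\om)$. The elliptic and Sobolev estimates at scale $t$ give
\[
\|(1+t^2A)^{-6}\de_\om\|^2_{L^2}\le C_0\,\ell^{p+2\alpha}t^{-2p-2\alpha}\le C_0\,\ell^pt^{-2p}.
\]
Taking the direct integral over $t$, we obtain a Gram representation with $\mathsf g_0^2=C_0\int_\ell^\infty(\ell/t)^p\,dt/t$. Higher powers of $1+t^2A$ give $|\Ga_j|\le C$.

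For b) take $u_\om=(1+\ell^2A)^{-6}\de_\om$ and $v_{\om'}=(1+\ell^2A)^6\Ga'\de_{\om'}$.

For c) fix $i$ such that $M$ is tame at $\ell_i$. The argument for a) gives the Gram constant $\mathsf g_0$ for $G_j-G_i$. Since $\|G\|\le1$, the operator $G_i=\chi_iG\chi_i$ has Gram constant $C\ell_j^{p/2}$ at scale $\ell_j$, which is at most $1$ for large $j$. If $w$ is a bounded function with $|\nabla w|\le\frac12$, the real part of the form of $e^wAe^{-w}$ is at least $\frac34$. Hence $\|e^wA^{-1}e^{-w}\|\le\frac43$. Together with local elliptic regularity and the finite range of $\chi_j$, this gives the exponential decay. For the second term in (\ref{test}) we use in addition $\|(\chi_j-1)f\|_{H^{12}}\le C\ell_j^2\|f\|_{H^{14}}$. \qed

\section{The Action and the Flow Equation}

The ultraviolet cutoff is $\vep=\ell_J$. With $R$ the scalar curvature, the bare interaction is the integral of the density
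\begin{equation}\label{bare}
U_{J,x}(\psi)=c^\vep(\psi,\psi)^2(x)+z^\vep(\psi,P\psi)(x)+\big(a^\vep+\xi^\vep R(x)\big)(\psi,\psi)(x).
\end{equation}
In Model II we shall have $\xi^\vep=0$. Let $\E_\Ga$ be the Gaussian Grassmann expectation with covariance $\Ga$; its moments are Pfaffians. For a polynomial $F$ in smeared fields $\psi(f)=\int\langle f,\psi\rangle$, and for a bounded set $\La\subset M$, put
\begin{equation}\label{fint}
\langle F\rangle_{J,\La}=\frac1{Z_{J,\La}}\,\E_G\Big[F\,\exp\Big(-\int_\La U_{J,x}(\chi_J\psi)\,dx\Big)\Big],
\end{equation}
where $Z_{J,\La}$ is the expectation with $F=1$. A Pfaffian of size $n$ with Gram constant $\mathsf g$ is bounded by $\mathsf g^n$. The expansion of the exponential therefore converges, and numerator and denominator are entire functions of the bare constants. That $Z_{J,\La}\ne0$ has to be proven. On a closed manifold we take $\La=M$.

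The bare constants will be holomorphic functions of the renormalized coupling $\la$, vanishing at $\la=0$. On any admissible $M$, the connected Schwinger functions $S_n^J(f_1,\dots,f_n)$ with $\La=M$ are then defined as formal power series in $\la$, since every connected Feynman graph converges absolutely by Lemma 1c). We shall show that these series converge near $0$ and continue holomorphically to a sector which does not depend on $J$. On closed manifolds the continuation agrees with (\ref{fint}). On open manifolds it defines the regularized theory in infinite volume.

We integrate out the slices $\Ga_J,\Ga_{J-1},\dots$ in turn, and keep the effective interaction in the form of a {\it density}. By this we mean a family $U=(U_x)_{x\in M}$ of even functionals of $\psi$, where $U_x$ is concentrated near $x$ but need not be local. With $\E^T_\Ga$ the truncated expectation over a field $\eta$, define
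\begin{align}
T_k(U^1,\dots,U^k)_x&=\int dx_2\cdots dx_k\;\E_\Ga^T\big[U^1_x(\psi+\eta);U^2_{x_2}(\psi+\eta);\dots;U^k_{x_k}(\psi+\eta)\big],\\
\cR(U,\Ga)&=\sum_{k\ge1}\frac{(-1)^{k-1}}{k!}\,T_k(U,\dots,U).\label{RG}
\end{align}
Terms independent of $\psi$ are discarded. We write $\cR_j=\cR(\cdot,\Ga_j)=\cL_j+\cN_j$, where $\cL_j$ is the term with $k=1$. Our flow equation is
\begin{equation}\label{FE}
U_{j-1}=\cR_j(U_j)-\tau_jO_\Delta,\qquad O_{\Delta,x}=\Delta(\psi,\psi)(x).
\end{equation}
The $\tau_j$ are numbers, to be fixed in Section 5, and they vanish in Model II. Since $O_\Delta$ is a total derivative, they do not affect the integral of the density. The cumulant expansion and the addition rule for Gaussian covariances give
\begin{equation}\label{eff}
\int U_{j,x}(\psi)\,dx=-\log\E_{G_J-G_j}\exp\Big(-\int U_{J,x}(\psi+\eta)\,dx\Big),
\end{equation}
as formal power series and up to terms independent of $\psi$. So (\ref{FE}) is Polchinski's equation, integrated over one slice and written for densities.

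\section{Norms and Tree expansions}

\ihead{Definition 2} We consider functionals
\[
F(\psi)=\sum_{n=2,4,\dots}F_n(\psi),\qquad F_n(\psi)=\int\nu_n(d\om_1\cdots d\om_n)\,\psi(\om_1)\cdots\psi(\om_n),
\]
where $\nu_n$ is a complex measure on $n$-tuples of legs with $\alpha_i\le q$. Two sequences of measures represent the same functional if they define the same antisymmetric forms on test sections. At scale $\ell$ and base point $x$ put
\begin{equation}\label{norm}
\|F\|_{q,h,\ka}=\ell^{2p}\,\inf\sum_nh^n\int e^{\ka\max_id(x,y_i)/\ell}\,d|\nu_n| ,
\end{equation}
the infimum being over all representations. For a density, $U_x$ is measured with base point $x$, and\footnote{Families of measures are understood to be measurable in $x$. A pointwise bound on a density means a bound on one such family representing it. All our operations preserve measurability.}
\[
\|U\|=\sup_x\|U_x\|,\qquad [U](x)=\ell^{-2p}\int_{B(x,\ell)}\|U_y\|\,dy,\qquad[U]=\sup_x\,[U](x).
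\]
The norm of {\it level} $s\in\{0,1,2,3\}$ has the parameters $(q,h,\ka)=(3+2s,\ h_*^{4-s},\ 2^{4-s})$.

\medskip
The norms (\ref{norm}) are quotient norms of spaces of measures, hence complete. They decrease as the level increases. The number $h_*\ge\mathsf g_0+3$ is a constant of type $C_0$; it is also chosen larger than the factors per leg produced by the changes of coordinates in Section 6.

We use the tree formula of Brydges, Battle and Federbush in the following form; see [Les] and the appendices of [GMR]. The truncated expectation of $k$ monomials is a sum over all sets $\mathsf T$ of $k-1$ pairs of $\eta$-legs which join the monomials into a tree. The term belonging to $\mathsf T$ is
\begin{equation}\label{BBF}
\pm\prod_{(\om,\om')\in\mathsf T}\Ga(\om,\om')\int d\mathsf P_{\mathsf T}(t)\ {\rm Pf}\big[\,t_{i(\om)i(\om')}\,\Ga(\om,\om')\big].
\end{equation}
The Pfaffian runs over the remaining $\eta$-legs, $i(\om)$ labels the monomial containing $\om$, and $\mathsf P_{\mathsf T}$ is a probability measure on positive semidefinite $k\times k$ matrices with unit diagonal. By Gram's inequality and ${\rm Pf}^2=\det$, the Pfaffian is bounded by one Gram constant per leg.

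\head{Lemma 2} {\it Let $M$ be tame at $\ell$, let $0<\ka\le\frac14$, and let $\Ga$ have Gram constant $\mathsf g\le h-2$. Assume
\[
|\Ga(\om,\om')|\le Be^{-4\ka d(y,y')/\ell},\qquad\sup_y\ \ell^{-2p}\int e^{-2\ka d(x,y)/\ell}\,dx\le B ,
\]
and put $\langle U\rangle(x)=\sup_ye^{-\ka d(x,y)/\ell}[U](y)$. Then $\|T_1(U)_x\|_{q,1,2}\le\|U_x\|$, and for $2\le i\le k$
\begin{equation}\label{tree}
\|T_k(U^1,\dots,U^k)_x\|_{q,1,\ka}\le k!\,(C_0B^2)^{k-1}\,\|U^1_x\|\ \langle U^i\rangle(x)\prod_{l\ne1,i}[U^l].
\end{equation}
The norms on the right have parameters $(q,h,2)$. The discarded constants, multiplied by $\ell^{2p}$, obey the same bounds.}

\ihead{Proof} Take $\ell=1$. For $k=1$ each leg is either external, with weight $1$, or integrated, with weight $\mathsf g$. This gives the first claim.

For $k\ge2$ consider monomials with $n_l$ legs at distance at most $\varrho_l$ from $x_l$, where $x_1=x$. Fix a tree on $\{1,\dots,k\}$ with degrees $d_l$. At the vertex $l$, the choice of the legs which carry tree lines and the weights of the other legs contribute at most
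\[
d_l!\binom{n_l}{d_l}(1+\mathsf g)^{n_l-d_l}\le d_l!\,h^{n_l}.
\]
Let $\mathsf D$ be the sum of $2\sum_l\varrho_l$ and the lengths of the tree lines. Every leg and every $x_l$ lies within $\mathsf D$ of $x$. The weight in the norm on the left of (\ref{tree}) is therefore at most $e^{2\ka\mathsf D}e^{-\ka d(x,x_i)}$. The factor $e^{2\ka\mathsf D}$ uses half of the decay of each line, and at most $e^{\varrho_l}$ of the weight $e^{2\varrho_l}$ available at each vertex.

Root the tree at $1$. If a line joins a leg at $y$ of the parent to a leg at $y'$ of the child $l$, we are left with
\[
Be^{-2\ka d(y,y')-\varrho_l}\le Be^{-2\ka d(y,x_l)} .
\]
Now integrate, starting from the leaves. The vertex $l$ gives $C_0B^2[U^l]$, and the vertex $i$, with its extra factor, gives $C_0B^2\langle U^i\rangle(x)$. By Cayley's formula, the sum of $\prod_ld_l!$ over all trees equals $(k-2)!\sum_{(d_l)}\prod_ld_l$, which is at most $(k-2)!\,8^k$. \qed

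When the scale is changed from $\ell$ to $L\ell$, a monomial with $n$ legs and $\alpha=\sum\alpha_i$ derivatives acquires the factor
\begin{equation}\label{pc}
L^{2p-np/2-\alpha}.
\end{equation}
Passing at the same time from the parameters $(q,1,\frac14)$ to those of a level with the same $q$ costs at most $h_*^{4n}$, because $16/L\le\frac14$. Since $h_*^4\le L^{1/2}$, the total factor is at most $C_0L^p$. It is at most $C_0L^{-1}$ for {\it irrelevant} monomials, those with $np/2+\alpha>2p$.

\head{Lemma 3} {\it Let $M$ be tame at $\ell_{j-1}$. Use norms of any one level, at scale $\ell_j$ for the argument and at scale $\ell_{j-1}$ for the value. There is $\de_1>0$, independent of $j$ and $M$, such that $\cR(U,\Ga_j+\Ga')$ is holomorphic and bounded by $C\|U\|$ for $\|U\|<\de_1$ and skew $\Ga'$ of range $4\ell_{j-1}$ with $|\Ga'|<\de_1$. Its linear and nonlinear parts satisfy
\begin{align}
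\|\cL U_x\|&\le C_0L^p\,\|U_x\|,\label{lin}\\
\|\cN(U)_x-\cN(V)_x\|&\le C\de\,\big(\|U_x-V_x\|+\langle U-V\rangle(x)\big),\label{lip}
\end{align}
the second bound whenever $[U],[V],\|V_x\|\le\de\le\de_1$. Here $\langle\cdot\rangle$ is taken with $\ka=\frac14$.}

\ihead{Proof} By Lemma 1, Lemma 2 applies with $\ka=\frac14$ and $B\le C$. The series (\ref{RG}) thus converges geometrically. It is a convergent and uniformly bounded sum of polynomials in $(U,\Ga')$, hence holomorphic. For (\ref{lip}) replace $U$ by $V$ in $T_k$ one argument at a time, beginning with the first. Finally apply (\ref{pc}). \qed

\section{Boundary and renormalization conditions}

In this section $M=\R^{2p}$ and norms have level $0$. A translation invariant density is identified with its value $F$ at the origin. We consider $F$ which are invariant under the internal group, rotations and reflections. In Model II the reflection $x_1\to-x_1$ acts on spinors by $i\gamma(e_2)$.

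Let $\Loc\,F$ be the local polynomial at $0$, of dimension at most $2p$, whose quadratic part agrees with $F_2$ on pairs of polynomials of total degree at most $p$, and whose quartic part agrees with $F_4$ on constants. The projection $\Loc$ is bounded by $C_0$ and commutes with the symmetries. Expand the legs of each monomial which is not irrelevant around $0$, with an integral remainder of the lowest irrelevant order. This produces at most three derivatives, and a polynomial in the positions which is absorbed by lowering $\ka$. Hence
\begin{equation}\label{taylor}
F-\Loc\,F\ \mbox{is represented by irrelevant monomials of norm}\ \ \|\cdot\|_{3,1,1/4}\le C_0\|F\|_{3,1,2}.
\end{equation}

By the first fundamental theorem for $Sp(2N)$ and $O(N)$, an invariant polynomial in $\psi(0)$ is a polynomial in $(\psi,\psi)$. The invariant quadratic terms with $1$ to $p$ derivatives are spanned by $(\psi,P\psi)$ and, in Model I, by $O_\Delta$. (In Model II reflections exclude $(\psi,\Om D\psi)$.) At scale $\ell_j$ we therefore have a unique decomposition
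\begin{equation}\label{dec}
F=\mu(F)\,O_2+z(F)\,O_z+\la(F)\,O_4+\tau(F)\,O_\Delta+K(F),\qquad\Loc\,K(F)=0,
\end{equation}
with $\tau=0$ in Model II, where
\[
O_2=\ell_j^{-p}(\psi,\psi)(0),\qquad O_z=(\psi,P\psi)(0),\qquad O_4=b^{-1}(\psi,\psi)^2(0).
\]
The normalization $b$ is the one-loop coefficient computed in the appendix,
\begin{equation}\label{b}
b=\frac{N-4}{\pi^2}\quad\mbox{(Model I)},\qquad b=-\frac{4(N-2)}{\pi}\quad\mbox{(Model II)}.
\end{equation}

A {\it trajectory} is a solution $(V_j)_{0\le j\le J}$ of (\ref{FE}) with $\tau_j=\tau(\cR_j(V_j))$ and with the {\bf boundary condition}
\[
K(V_J)=0,\qquad\tau(V_J)=0 .
\]
Then $\tau(V_j)=0$ for all $j$. We write the flow as $V_{j-1}=\cR^\flat_j(V_j)$, with linear part $\cL^\flat_j$, and denote the components of $V_j$ by $\mu_j,z_j,\la_j$. The {\bf renormalization conditions} are
\begin{equation}\label{rc}
\mu_0=z_0=0,\qquad\la_0=\la .
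\end{equation}

We have $\cL_j^\flat O_z=O_z$, and $\cL^\flat_jO_4-O_4$ is a bounded multiple of $O_2$. With (\ref{taylor}) and (\ref{pc}) we find, for $F'=\cL^\flat_jF$,
\begin{equation}\label{tri}
\begin{gathered}
\|K(F')\|\le C_0L^{-1}\|K(F)\|,\qquad|z(F')-z(F)|+|\la(F')-\la(F)|\le C\|K(F)\|,\\
|\mu(F)-L^{-p}\mu(F')|\le C\big(|\la(F)|+\|K(F)\|\big).
\end{gathered}
\end{equation}
A {\it weight} is a positive sequence with $L^{-1/2}\le w_j/w_{j-1}\le L^{1/2}$. We put $|X|_w=\max_j\|X_j\|/w_j$.

\head{Lemma 4} {\it Let $X_{j-1}=\cL_j^\flat X_j+Y_j$ for $1\le j\le J$, with $\tau(X_j)=0$ and $\mu(X_0)=0$. Then
\begin{equation}\label{hyp}
|K(X)|_w\le C\Big(|Y|_w+\frac{\|K(X_J)\|}{w_J}\Big),\qquad|\mu(X)|_w\le C\big(|Y|_w+|K(X)|_w+|\la(X)|_w\big).
\end{equation}
If moreover $w_j\ge2w_{j-1}$ and $z(X_0)=\la(X_0)=0$, then $|X|_w$ obeys the first of these bounds.}

\ihead{Proof} Iterate (\ref{tri}) downwards from $J$ for $K$, and upwards from $0$ for $\mu$. After division by the weight, both recursions contract by a factor of at most $\frac12$. For $z$ and $\la$ sum the increments upwards from $0$ and use $\sum_{k\le j}w_k\le2w_j$. \qed

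For $\la_*>0$ define the star-shaped domains
\begin{equation}
D_J=\Big\{|\la|<\la_*\ :\ |\arg\la|<\frac{3\pi}4\ \mbox{ or }\ |\la|<\frac1{2J\log L}\Big\}.
\end{equation}

\head{Proposition 1} {\it There is $\la_*>0$ such that for every $J\ge1$ and $\la\in D_J$ there is a trajectory $V^J$ satisfying (\ref{rc}). It is holomorphic in $\la$, real for real $\la$, and}
\begin{gather}
\|V_j^J\|+|\tau^J_j|\le C|\la|,\qquad\frac1{\la_j}=\frac1\la+\big(1+O(\la)\big)\,j\log L+O(1),\label{flat1}\\
\|V_j^{J+1}-V_j^J\|+|\tau_j^{J+1}-\tau_j^J|\le C|\la|\,2^{j-J}\qquad(j\le J,\ \la\in D_{J+1}).\label{flat2}
\end{gather}

\noindent{\it Proof}:
A) {\it Local uniqueness.} Consider trajectories with $\max_j\|V_j\|<\de_2$. The difference $X$ of two of them satisfies the equation of Lemma 4 with $\|Y_j\|\le C\de_2\|X_j\|$. Take $w_j=2^j$ and fix $\de_2$ small. It follows that two such trajectories with the same $(\mu_0,z_0,\la_0)$ coincide. So $(\mu_J,z_J,\la_J)\mapsto(\mu_0,z_0,\la_0)$ is an injective holomorphic map on an open neighbourhood of $0$ in $\mathbb C^3$. It is therefore biholomorphic onto an open set. What remains is to find an a priori bound, uniform in $J$.

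\medskip\noindent
B) {\it The Gaussian trajectories and their first variation.} Let $V^{(0)}(\zeta)$ start from $\zeta O_z$. Put $\mathsf G=(G_J-G_j)\Om$ and $\mathsf F=(1+2\zeta\mathsf GP)^{-1}$. By (\ref{eff}), the integral of $V_j^{(0)}$ equals $\zeta\int(\psi,P\mathsf F\psi)$ as a power series in $\zeta$. The symbol of $P\mathsf F-P$ vanishes to order $2p\ge p+1$ at zero momentum. Hence $\mu_j=\la_j=0$ and $z_j=\zeta$. By (\ref{tri}) and (\ref{lip}), downward induction gives $\|K(V_j^{(0)})\|\le C|\zeta|^2$. Thus $V^{(0)}(\zeta)$ is holomorphic, and stays in the region of part A), on a disc independent of $J$.

Let $V^{(1)}(\zeta)$ be the derivative of the trajectory with respect to $\la_0$ at $(\mu_0,z_0,\la_0)=(0,\zeta,0)$, and denote its components by $\dot\mu_j,\dot z_j,\dot\la_j$. The first variation of (\ref{eff}) is a Gaussian expectation with mean $\mathsf F\psi$. So the integral of $V_j^{(1)}$ is
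\[
\int\Big\{\dot\la_J\,b^{-1}(\mathsf F\psi,\mathsf F\psi)^2+\dot z_J\,(\mathsf F\psi,P\mathsf F\psi)+\dot\mu_j\ell_j^{-p}(\mathsf F\psi,\mathsf F\psi)\Big\},
\]
where the tadpole is included in the last term. By (\ref{slice}), the symbol $\hat{\mathsf G}(0)$ is a scalar of size $O(\ell_j^2)$. We read off
\[
\dot\la_j=\dot\la_J=1,\qquad\dot z_j=\dot z_J-4\zeta\,\ell_j^{-p}\,\hat{\mathsf G}(0)\,\dot\mu_j .
\]
At $j=0$ this gives $\dot z_J=0$, so that $|\dot z_j|\le C|\zeta\dot\mu_j|$. Now $V^{(1)}$ satisfies the equation of Lemma 4 with $\|Y_j\|\le C|\zeta|\,\|V_j^{(1)}\|$. Hence (\ref{hyp}) with $w=1$ yields $\|V_j^{(1)}(\zeta)\|\le C$ on a disc independent of $J$. Note that $V_j^{(1)}(0)=O_4+\dot\mu_jO_2$.

\medskip\noindent
C) {\it The a priori bound.} Let $V$ satisfy (\ref{rc}) with $\la\neq0$, and let $\de=\max_j\|V_j\|$ be sufficiently small. For $u=(\zeta,\la')$ put $\Phi_j(u)=V_j^{(0)}(\zeta)+\la'V_j^{(1)}(\zeta)$. The equation $\zeta_j+\la_j\dot z_j(\zeta_j)=z_j$ has a unique small solution $\zeta_j=O(\de)$, and $\zeta_0=0$. With $u_j=(\zeta_j,\la_j)$ we then have $V_j=\Phi_j(u_j)+X_j$, where
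\begin{equation}\label{Xbc}
z(X_j)=\la(X_j)=0,\qquad\mu(X_0)=0,\qquad K(X_J)=0 .
\end{equation}
The function $\cR_j^\flat\circ\Phi_j-\Phi_{j-1}$ is holomorphic and bounded on a fixed polydisc, and vanishes to second order on $\la'=0$. Let $B_j$ be its coefficient of $\la'^2$ at $u=0$. By Cauchy's estimates $B_j$ is bounded, and the flow equation takes the form
\begin{equation}\label{sys}
X_{j-1}+\alpha_jO_z+\beta_jV_{j-1}^{(1)}(0)=\cL_j^\flat X_j+Y_j ,
\end{equation}
where $(\alpha_j,\beta_j)=u_{j-1}-u_j$ and
\[
Y_j=\la_j^2B_j+O(\de)\big(|\la_j|^2+\|X_j\|+|\alpha_j|+|\beta_j|\big).
\]
For given $Y$, the linear system (\ref{Xbc}), (\ref{sys}) has a unique solution $(X,\alpha,\beta)$. One determines first $K(X)$, then $\alpha$ and $\beta$ from the $z$- and $\la$-components, and last $\mu(X)$. By (\ref{tri}) and (\ref{hyp}), for every weight,
\begin{equation}\label{sysb}
|X|_w+|\alpha|_w+|\beta|_w\le C|Y|_w .
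\end{equation}

Put $\bar\la_j=\max_k2^{-|j-k|}|\la_k|$. The weight $w_j=\bar\la_j^2$ gives $\|X_j\|+|u_{j-1}-u_j|\le C\bar\la_j^2$. In fact $\bar\la_j=|\la_j|$. Indeed, if the maximum is attained at $k$, then $\bar\la_k=|\la_k|$, and so $|\la_{k\pm1}|\ge(1-C\de)|\la_k|$. If $k\ne j$, the neighbour of $k$ in the direction of $j$ would give a larger value. We have shown that
\begin{equation}\label{second}
\|X_j\|+|u_{j-1}-u_j|\le C|\la_j|^2 .
\end{equation}

Let $(X^\circ,\alpha^\circ,\beta^\circ)$ solve the linear system with $Y_j=B_j$. This solution is bounded and does not depend on $\la$. By (\ref{second}), the sequence $(X_j,\alpha_j,\beta_j)-\la_j^2(X_j^\circ,\alpha_j^\circ,\beta_j^\circ)$ solves the system with a source of size $O(\de|\la_j|^2)$. Applying (\ref{sysb}) once more, we get $\la_{j-1}=\la_j+(\beta_j^\circ+O(\de))\la_j^2$, and hence
\begin{equation}\label{inv}
\frac1{\la_j}=\frac1\la+\sum_{k=1}^j\beta_k^\circ+O(\de j).
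\end{equation}
Letting $\la\to0$ at fixed $J$ shows that $\sum_{k\le j}\beta_k^\circ$ is the coefficient of $\la^2$ in $\la_0-\la_j$. By the appendix it equals $j\log L+O(1)$.

For $\la\in D_J$ and $0\le t\le J\log L$ we have $|\la^{-1}+t|\ge\frac13(|\la|^{-1}+t)$. So there is $\de_3<\de_2$, independent of $J$, such that for $\de\le\de_3$ and small $\la_*$, (\ref{inv}) implies
\[
|\la_j|\le4\,\big(|\la|^{-1}+j\big)^{-1}.
\]
Then (\ref{second}) gives $|\zeta_j|\le C\sum_k|\la_k|^2\le C|\la|$, and finally $\de\le C|\la|$.

\medskip\noindent
D) {\it Conclusion.} Choose $\la_*$ so that this last bound is below $\de_3/2$. The set of $\la\in D_J$ for which there is a trajectory with (\ref{rc}) and $\de<\de_3$ contains $0$. It is open by A). It is closed in $D_J$ by C) and compactness of the initial data in $\mathbb C^3$. So it is all of $D_J$. Holomorphy and reality follow from A), and (\ref{flat1}) follows from C). For (\ref{flat2}) apply Lemma 4 to $V^{J+1}-V^J$ on $0\le j\le J$, with $w_j=2^j$ and $\|K(V_J^{J+1})\|\le C|\la|$. \qed

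\section{Curvature and the minimal form of the bare action}

Fix a smooth radial function $\theta$ on $\R^{2p}$, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$. Put
\[
\rho_j=(j+1)^2,\qquad r_j=\rho_j\ell_j .
\]
Given $x\in M$ and an orthonormal frame at $x$ (a spin frame in Model II), let $\iota_x\psi(u)$ be the parallel transport of $\psi(\exp_xu)$ back to $x$. We transplant a functional $F$ on $\R^{2p}$ to $M$ by
\begin{equation}
(\cT_jF)_x(\psi)=F\big(\theta(\cdot/r_j)\,\iota_x\psi\big).
\end{equation}
For invariant $F$ this does not depend on the frame. Suppose $M$ is tame at $r_j$. Distances from $x$ are preserved, and each leg becomes a combination of legs of no higher order whose total coefficient is bounded by a universal constant. So $\cT_j$ is bounded from level $s$ to level $s+1$.

To compare one step of the flow on $M$ with the flat one, we perturb the flat metric. Let $H$ be a smooth real matrix valued function, supported in $|v|\le20$, with $H(0)=0$. Let $\|H\|$ be its $C^{k_1}$ norm, for a fixed large $k_1$. Denote by $M_H$ the space $\R^{2p}$ with the orthonormal coframe $1+H(u/r_j)$. This coframe also trivializes $E$ and fixes the frames in the transplantation $\cT_j^H$. Functionals on $M_H$ are measured in the flat norms. In the next lemma $\cR_j$ is the flat map, applied to translation invariant densities, and $\cR_j'$ is its derivative.

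\head{Lemma 5} {\it Let $F$ have level $0$ and $W$ level $1$, and let $\|F\|$, $\|W\|$, $\|H\|$ be smaller than a constant independent of $j$. Then, in the norm of level $2$ at scale $\ell_{j-1}$,
\begin{multline}\label{expand}
\cR_j^{M_H}\big(\cT_j^H(F+W)\big)_0=\cR_j(F)+\cR_j'(F)W+\cS_j(F)H\\
+O\Big(\|F\|\big(\rho_j^2\|H\|^2+e^{-\rho_j}\big)+\|W\|\big(\rho_j\|H\|+\|W\|+e^{-\rho_j}\big)\Big).
\end{multline}
The term $\cS_j(F)H$ is linear in $H$, holomorphic in $F$ and covariant under the symmetries. Its norm of level $1$ is at most $C\rho_j\|F\|\,\|H\|$.}

\ihead{Proof} We use units in which $\ell_j=1$. The left side equals the flat expression $\cR(U^H,\Ga_j^H)_0$, where $\Ga_j^H$ is the slice on $M_H$ and
\[
U^H_y=\det\big(1+H(y/\rho_j)\big)\,\big(\cT_j^H(F+W)\big)_y .
\]
We replace $H$ by $tH$, $0\le t\le1$, and differentiate both arguments $k\le2$ times in $t$.

{\it The covariance.} The $k$-th derivatives of the coefficients of $A$ and $Q$ are $O(\|H\|^k)$ in $C^{k_1-2}$. By Duhamel's formula and the energy inequality, $\pa_t^k\cos(s\sqrt A)$ is $O(\|H\|^k)$ between Sobolev spaces for $|s|\le2L$, with a loss of at most $2k$ derivatives. By elliptic regularity $\pa_t^k(1+A)^{-n}$ is $O(\|H\|^k)$, with a gain of $2n$ derivatives. In (\ref{slice}) extract a factor $(1+A)^{-n}$ on each side; the remaining function of $\sqrt A$ still has a smooth, compactly supported Fourier transform. For $n$ and $k_1$ large, Sobolev embedding gives $|\pa_t^k\Ga_j^{tH}|\le C\|H\|^k$. The Euclidean range is at most $4L$.

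{\it The density.} The exponential map of $M_{tH}$ at $y$ is $u\mapsto\rho_j\,{\rm Exp}_{y/\rho_j}(u/\rho_j)$, where ${\rm Exp}$ belongs to the coframe $1+tH$. Parallel transport scales in the same way, without the prefactor. Only $|u|\le2\rho_j$ occurs, so we need the geodesic and transport equations of $1+tH$ only over a bounded length. There the solutions depend smoothly on the data, with universal bounds. Consequently each leg of $F$ at $u$ becomes a bounded combination of Euclidean legs within distance $2|u|$ of $y$. Each $t$-derivative adds at most one derivative to one leg and gives a factor $O(\rho_j\|H\|)$. The constants per leg, and the $n^k$ terms of the product rule, are absorbed by the decrease of $h$. Hence $\pa_t^k$ of the density has norm at most $C(\rho_j\|H\|)^k\|F\|$ at the next level. The same holds for $W$.

Now apply Lemma 3, Cauchy's estimates and Taylor's formula in $t$. For $W=0$ we expand to first order at level $1$, and this defines $\cS_j(F)H$. At level $2$ we expand to first order in $W$, and replace $H$ by $0$ in the term linear in $W$. Finally, $\cT_j^0F-F$ involves only monomials with a leg at $|u|\ge\rho_j$. Its norm at the next level is therefore $O(e^{-\rho_j}\|F\|)$, and likewise for $W$. \qed

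In normal coordinates at $x$, the radially parallel coframe has the expansion $e(u)=1+e^{\Rm(x)}(u)+O(|u|^3)$. Here $e^{\mathsf R}$ is a homogeneous quadratic polynomial which depends linearly and equivariantly on the algebraic curvature tensor $\mathsf R$. We put $H^{\mathsf R}(v)=\theta(v/10)\,e^{\mathsf R}(v)$.

In Model II we set $W_j=0$ and $\xi_j=0$. In Model I we look for linear, $O(4)$-equivariant maps $\mathsf R\mapsto W_j[\mathsf R]$ into the $Sp(2N)$-invariant functionals of level $1$, such that
\begin{equation}\label{Weq}
W_{j-1}[\mathsf R]=L^{-2}\Big(\cR_j'(V_j)\,W_j[\mathsf R]+\rho_j^2\,\cS_j(V_j)H^{\mathsf R}\Big).
\end{equation}
An invariant linear function of $\mathsf R$ is a multiple of its scalar curvature $R$. So we can write
\[
W_j[\mathsf R]=\xi_j\,R\,O_2+W_j^\perp[\mathsf R],
\]
where the quadratic part of $W_j^\perp$ vanishes on constant fields. We impose $W_J^\perp=0$ and $\xi_0=0$.

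The map $L^{-2}\cL_j$ sends $RO_2$ to the corresponding term at the next scale. By first order Taylor expansion and (\ref{pc}), its $\perp$-component has norm at most $L^{-2}\cdot C_0L$. This is the structure (\ref{tri}), with $W^\perp$ in place of $K$ and with one marginal component $\xi$. So the last assertion of Lemma 4 applies. Moreover $\cR_j'(V_j)-\cL_j=O(\la)$, and the source in (\ref{Weq}) is $O(|\la|\rho_j^3)$. After decreasing $\la_*$, a Neumann series with weight $2^j$ gives a unique solution, holomorphic on $D_J$ and real for real $\la$. By (\ref{flat2}), the difference of the solutions for $J+1$ and $J$ has a source $O(|\la|4^j2^{-J})$ and a boundary value $O(|\la|2^J)$. Using the weight $4^j$ for it, we obtain
\begin{equation}\label{Wb}
\|W_j^J\|\le C|\la|\,2^j,\qquad\|W_j^{J+1}-W_j^J\|\le C|\la|\,4^j2^{-J}.
\end{equation}

The bare constants in (\ref{bare}) are now fixed, without reference to any manifold:
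\begin{equation}\label{const}
c^\vep=\la_J/b,\qquad z^\vep=z_J,\qquad a^\vep=\vep^{-p}\mu_J,\qquad\xi^\vep=\xi_J .
\end{equation}
On an admissible manifold we define the approximate trajectory
\begin{equation}
\tilde U_{j,x}=\Big(\cT_j\big(V_j+\ell_j^2\,W_j[\Rm(x)]\big)\Big)_x .
\end{equation}
By equivariance it does not depend on the frames. The Christoffel symbols and the spin connection vanish at the centre of normal coordinates. Therefore $\tilde U_J$ is exactly the bare density (\ref{bare}), and $\cT_jO_\Delta=O_\Delta$. From now on all norms on $M$ have level $3$.

\head{Proposition 2} {\it Let $M$ be admissible. There is $j_0$, depending only on the geometric bounds, such that for $j_0<j\le J$ and small $\la\in D_J$}
\begin{equation}\label{cons}
\big\|\cR_j^M(\tilde U_j)-\tau_jO_\Delta-\tilde U_{j-1}\big\|\le C|\la|\,\ell_j^{\,p+1/2}.
\end{equation}

\noindent{\it Proof}: Fix $x$, and let $H(v)=\theta(v/10)\,(e(r_jv)-1)$. For large $j$ we have $2\ell_{j-1}\le r_j$, and
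\[
\|H\|\le Cr_j^2,\qquad\|H-r_j^2H^{\Rm(x)}\|\le Cr_j^3 .
\]
The balls of radius $10r_j$ around $x\in M$ and around $0\in M_H$ are isometric.

Let $1_B$ restrict a density to base points in $B(x,r_j)$, and put $Y=\cR_j^M(1_B\tilde U_j)_x$. By (\ref{lip}), $Y$ differs from $\cR^M_j(\tilde U_j)_x$ by $O(|\la|e^{-\rho_j/4})$. All legs which enter $Y$ lie in $B(x,3r_j)$. So by Lemma 1a) we may compute $Y$ on $M_H$, where we use the flat norm of level $2$. There we replace $\Rm(y)$, for $y\in B(x,r_j)$, by $\Rm(x)$, at the cost of $O(|\la|2^j\ell_j^2r_j)$. We then remove $1_B$, again by (\ref{lip}), and apply Lemma 5 with $F=V_j$ and $W=\ell_j^2W_j[\Rm(x)]$.

In Model I the flat flow equation and (\ref{Weq}) give
\[
Y=V_{j-1}+\tau_jO_\Delta+\ell_{j-1}^2W_{j-1}[\Rm(x)]+O\big(|\la|\,2^j\rho_j^4\,\ell_j^3\big).
\]
In Model II we include $\cS_j(V_j)H$ in the error, and get $Y=V_{j-1}+O(|\la|\rho_j^3\ell_j^2)$. Both errors are $O(|\la|\ell_j^{p+1/2})$.

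Finally apply $\cT_{j-1}$ at $x$. This map is bounded from level $2$ to level $3$. It returns $Y$ as a functional on $M$, because $r_{j-1}>3r_j$. \qed

\section{Renormalizability beyond perturbation theory}

For test sections $f_i$ supported in unit balls $B(y_i,1)$ we put
\[
\mathcal F(f)=n!\;e^{-\max_{i,k}d(y_i,y_k)/32}\,\prod_{i=1}^n\|f_i\|_{C^{30}} .
\]
General compactly supported test sections are finite sums of these.

\head{Theorem 1} {\it Consider Model I or Model II, with the bare interaction (\ref{bare}) and the constants (\ref{const}). For every admissible $M$ there are $\la_M,c,C>0$, depending on $M$ only through its geometric bounds, such that the following holds for $|\la|<\la_M$ and large $J$.

\medskip\noindent
i) The series $S_n^J$ converge near $\la=0$ and continue holomorphically to $D_J\cap\{|\la|<\la_M\}$. If $M$ is closed, then $Z_{J,M}\neq0$ on this domain, and the $S_n^J$ are the connected moments of (\ref{fint}).

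\medskip\noindent
ii) In the sector $|\arg\la|<3\pi/4$ the limits $S_n=\lim_{J\to\infty}S_n^J$ exist, and
\begin{equation}\label{main}
|S_n(f_1,\dots,f_n)|\le C^n\mathcal F(f),\qquad|(S_n-S_n^J)(f_1,\dots,f_n)|\le\vep^c\,C^n\mathcal F(f).
\end{equation}
iii) The Taylor coefficients of $S_n^J$ converge to limits $S_{n,k}$, the coefficients of renormalized perturbation theory. In the same sector
\begin{equation}\label{borel}
\Big|\Big(S_n-\sum_{k<r}S_{n,k}\la^k\Big)(f_1,\dots,f_n)\Big|\le C^{n+r}\,r!\,|\la|^r\,\mathcal F(f)\qquad(r\ge0).
\end{equation}
In particular $S_n$ is the Borel sum of its perturbation series.

\medskip\noindent
iv) The $S_n$ are covariant under isometries (spin isometries in Model II). For all small $\la>0$ we have $S_4\neq0$, so that the theory is not Gaussian.}

\ihead{Remark} By (\ref{flat1}), the bare coupling tends to zero like $1/\log\vep^{-1}$.

\ihead{Proof}
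A) {\it Stability.} Enlarge $j_0$ so that Lemma 1c) holds for $G_{j_0}$, and so that $M$ is tame at $r_j$ for $j\ge j_0$. Let $U_j$, $j_0\le j\le J$, solve (\ref{FE}) on $M$, with $U_J=\tilde U_J$ and with the numbers $\tau_j$ of the flat trajectory. By (\ref{lin}) and (\ref{lip}), on a small fixed ball $\cR_j^M$ has Lipschitz constant at most
\begin{equation}\label{lipc}
C_0L^p+1\le\tfrac12L^{p+1/2}.
\end{equation}
Put $e_j=\ell_j^{-p-1/2}\|U_j-\tilde U_j\|$. Then $e_J=0$, and Proposition 2 gives $e_{j-1}\le\frac12e_j+C|\la|$ as long as $U_j$ lies in this ball. Since $\|\tilde U_j\|\le C|\la|$, induction shows that it does so for small $\la_M$, and that
\begin{equation}\label{stab}
\|U_j-\tilde U_j\|\le C|\la|\,\ell_j^{\,p+1/2},\qquad\|U_j\|\le C|\la| .
\end{equation}

\noindent
B) {\it Convergence.} By (\ref{flat2}), (\ref{Wb}) and (\ref{stab}) we have, at any intermediate scale $j_0\le k\le J$,
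\[
\|U_k^{J+1}-U_k^J\|\le C|\la|\,\big(2^{k-J}+\ell_k^{\,p+1/2}\big).
\]
We propagate this bound to $j_0$, using (\ref{lipc}) and the bound (\ref{flat2}) on the $\tau_j$. The result is $C|\la|(L^{3k}2^{-J}+2^{-k})$. Choosing $k$ as the integer part of $J/(6\log_2L)$ gives
\begin{equation}\label{cauchy}
\|U_{j_0}^{J+1}-U_{j_0}^J\|\le C|\la|\,e^{-cJ}.
\end{equation}

\noindent
C) {\it The last step.} By Lemma 1c) and the bound on the volume growth, Lemma 2 applies to $G_{j_0}$ with $\ell=\ell_{j_0}$ and $\ka=\ell_{j_0}/8$. So for small $\la_M$ the density $\mathcal U=\cR(U_{j_0},G_{j_0})$ is holomorphic in $\la$. It is bounded, and Lipschitz in $U_{j_0}$, in a norm whose weight is $e^{\max_id(x,y_i')/8}$, where the $y_i'$ are the positions of the legs.

Completing the square in the generating functional and using (\ref{eff}), we find
\begin{equation}\label{schw}
S_n^J(f_1,\dots,f_n)=\de_{n,2}\int\langle f_1,Gf_2\rangle\ \pm\int dx\ \pa^n\mathcal U_x(\chi_JGf_1,\dots,\chi_JGf_n)
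\end{equation}
as formal power series. Here $\pa^n$ is the $n$-th derivative at $\psi=0$, and the sign depends only on $n$. By (\ref{test}), the last integrand is at most
\[
n!\,C^n\,e^{-\max_id(x,y_i)/8}\prod_i\|f_i\|_{C^{30}} .
\]
We have $\max_id(x,y_i)\ge\frac12d(x,y_1)+\frac14\max_{i,k}d(y_i,y_k)$, and $e^{-d(x,y_1)/16}$ is integrable. Hence the right side of (\ref{schw}) is holomorphic and bounded by $C^n\mathcal F(f)$. In the same way (\ref{cauchy}) and (\ref{test}) give
\begin{equation}\label{incr}
|(S_n^{J+1}-S_n^J)(f_1,\dots,f_n)|\le e^{-cJ}\,C^n\mathcal F(f),\qquad\la\in D_{J+1},\ |\la|<\la_M .
\end{equation}
This proves ii) and the first part of i).

If $M$ is closed, the constants discarded in the finitely many steps integrate to a holomorphic function $I(\la)$. The identity $Z_{J,M}=e^{-I}$ holds as a power series at $0$. Both sides are holomorphic on a connected domain, so it holds throughout, and $Z_{J,M}\neq0$. The moments are identified by the same argument.

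\medskip\noindent
D) {\it Borel summability.} The domain in (\ref{incr}) contains a disc of radius $c/J$. Let $m_J$ be the right side of (\ref{incr}), and put $t=J|\la|/c$. By Cauchy's estimate, the term of order $k$ in the Taylor series of $S_n^{J+1}-S_n^J$ is at most $t^km_J$. The remainder after $r$ terms is at most $3(2t)^rm_J$ on the whole domain. For $t\le\frac12$ this follows by summing the tail. For $t>\frac12$ it follows by bounding the function and the first $r$ terms separately. Since $\sum_JJ^re^{-cJ}\le C^{r+1}r!$, summation over $J$ gives the convergence of the coefficients and (\ref{borel}).

Watson's theorem [Ha] states that a holomorphic function with such uniform remainder bounds, on a sector of opening larger than $\pi$, is the Borel sum of its asymptotic series. This proves iii).

Covariance holds for each $J$ and passes to the limit. Finally, $S_{4,1}$ is, up to a sign, the fourth derivative of $b^{-1}\int(\psi,\psi)^2$ in the directions $Gf_1,\dots,Gf_4$. These can be any compactly supported smooth sections, so $S_{4,1}\ne0$. Now (\ref{borel}) with $r=2$ gives iv). \qed

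\section{Reflection positivity}

In this section we consider Model II.

\ihead{Definition 3} A {\it reflection} is an isometric involution $\vartheta$ of $M$ whose fixed set $\Sigma$ is a curve, possibly disconnected, which separates $M$ into two open sets $M_\pm$ exchanged by $\vartheta$. We require an orthogonal involutive lift to the spinor bundle, also denoted by $\vartheta$, which preserves the connection and Clifford multiplication. On $\Sigma$ it must equal $\Om\gamma(\nu)$, where $\nu$ is the outer normal of $M_+$.

\medskip
The other conditions force $\vartheta=\pm\Om\gamma(\nu)$ on each component of $\Sigma$. So for connected $\Sigma$ the last requirement only fixes the sign of the lift. On sections, $\vartheta D=D\vartheta$ and $\vartheta\Om=-\Om\vartheta$. Let $\mathcal A_+$ be the algebra generated by the $\psi(f)$ with $f$ smooth, complex and compactly supported in $M_+$. Let $\Theta$ be the antilinear, order reversing map with $\Theta\psi(f)=\psi(\vartheta\bar f)$. We write $\langle\cdot\rangle_M$ for the functional whose connected moments are the $S_n$.

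\head{Theorem 2} {\it Let $M$ be an admissible spin surface with a reflection. There is $\la_M'>0$, depending on $M$ only through its geometric bounds, such that for $0<\la<\la_M'$}
\[
\langle\,\Theta F\cdot F\,\rangle_M\ge0\qquad\mbox{\it for all }F\in\mathcal A_+ .
\]

We first improve (\ref{lin}). The discrete chiral transformation is $\sigma\psi=i\Om\psi$. It preserves $(\psi,D\psi)$ and changes the sign of $(\psi,\psi)$. Put $F^\pm=\frac12(F\pm F\circ\sigma)$ and, at scale $\ell$,
\[
\|F\|^*=\|F^+\|+\ell^{-1/2}\|F^-\| .
\]
Correspondingly $\Ga_j=\Ga_j^++\Ga_j^-$, where $\Ga_j^-$ is given by (\ref{slice}) with $Q$ replaced by $1$. Thus $|\Ga_j^-|\le C\ell_j$.

\head{Lemma 6} {\it After enlarging $j_0$, the following holds for $j>j_0$. The bound (\ref{lip}) is valid for the starred norms. For $O(N)$-invariant densities
\begin{equation}\label{linstar}
\|\cL_jU_x\|^*\le C_0L^{1/2}\,\|U_x\|^* .
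\end{equation}
Moreover, the solution constructed in Section 7 satisfies $\|U_j\|^*\le C|\la|$ for $j_0\le j\le J$.}

\ihead{Proof} For complex $|t|\le\ell_j^{-1/2}$ put $U^t=U^++tU^-$ and $\Ga^t=\Ga_j^++t\Ga_j^-$. Then $\|U^t_x\|\le\|U_x\|^*$, and Lemmas 2 and 3 apply to $\Ga^t$ if $j$ is large. The linear and nonlinear parts of $\cR(U^t,\Ga^t)$ are holomorphic in $t$, and composition with $\sigma$ replaces $t$ by $-t$. So the odd part at $t=1$ is the value of an odd function of $t$, and Schwarz's lemma gains a factor $\ell_j^{1/2}$. This proves the starred version of (\ref{lip}). It also shows that $F=\cL_jU_x$ satisfies $\|F\|^*_{9,1,2}\le C_0\|U_x\|^*$ at scale $\ell_j$.

We now change the scale. By (\ref{pc}) the contribution of $F^-$ is multiplied by at most $C_0L\cdot L^{-1/2}$. In $F^+$ every monomial is multiplied by at most $C_0$, except the quadratic ones without derivatives. In those we expand both legs around $x$ along minimizing geodesics. This gives remainders with one derivative, and a quadratic form in $\psi(x)$. Average this decomposition over the compact group generated by $O(N)$ and $\sigma$, which preserves the norms and fixes $F^+$. The only $O(N)$-invariant quadratic forms are the multiples of $(\psi,\psi)$, and these are odd. So the quadratic form averages to zero, and (\ref{linstar}) follows.

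For the flat trajectory we have
\[
V_{j-1}^-=\tfrac12\big\{\cR(V_j,\Ga_j)-\cR(V_j\circ\sigma,\Ga_j-2\Ga_j^-)\big\}=\cL_jV_j^-+O(\la)\big(\|V_j^-\|+\ell_j\big).
\]
For large $j$ the second equality follows from Lemma 3. For the finitely many other $j$ it holds because all terms are $O(\la)$. The functional $V_j^-$ has no $z$- or $\la$-component, and $\mu(V_0^-)=0$, $K(V_J^-)=0$. So (\ref{hyp}) with $w_j=\ell_j^{1/2}$ gives $\|V_j^-\|\le C|\la|\ell_j^{1/2}$. The claim on $M$ follows from (\ref{stab}), since $\cT_j$ commutes with $\sigma$. \qed

If $M$ is closed, let $\La=M$. Otherwise fix a maximal $\ell_{j_0}$-separated subset of $M$. Let $\La$ be the union of finitely many closed balls of radius $\ell_{j_0}$ with centres in this set, together with their mirror images. Such sets exhaust $M$. We remove a strip around the mirror, and put
\[
\La_\vep=\{x\in\La:\ d(x,\Sigma)>2\vep\}.
\]

\head{Proposition 3} {\it For small $\la>0$ we have $Z_{J,\La_\vep}\ne0$. For every polynomial $F$ in the smeared fields, $\langle F\rangle_{J,\La_\vep}\to\langle F\rangle_M$ as $J\to\infty$ and $\La\uparrow M$.}

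\ihead{Proof} For $Y=\Sigma$ or $Y=\pa\La$ put $\pi_j^Y(x)=e^{-d(x,Y)/\ell_j}$, with $\pi^\emptyset_j=0$. Let $j>j_0$. The points of $B(x,2\ell_{j-1})$ within distance $t$ of $Y$ have area at most $C_0t\ell_{j-1}$. For $\Sigma$ this holds because $\vartheta$ is linear in normal coordinates centred on $\Sigma$. For $\pa\La$ it holds because this set is locally contained in a bounded number of circles of radius $\ell_{j_0}$. Since $\pi_j^Y\le(\pi_j^Y)^{1/2}\,\pi_{j-1}^Y$, it follows that
\begin{equation}\label{thin}
\ell_{j-1}^{-2}\int_{B(x,2\ell_{j-1})}\pi_j^Y(y)\,dy\le C_0L^{-1}\,\pi_{j-1}^Y(x).
\end{equation}

Let $\hat U_j$ solve (\ref{FE}) with $\hat U_J=1_{\La_\vep}U_J$, and put $X_j=\hat U_j-1_\La U_j$. We claim that for small $\la\in D_J$
\begin{equation}\label{heal}
[X_j]^*(x)\le C_1|\la|\,\big(2^{j-J}\pi_j^\Sigma(x)+\pi_j^{\pa\La}(x)\big),\qquad j_0\le j\le J .
\end{equation}
By Lemma 6 we can fix $C_1\ge1$ so that this holds for $j=J$. Assume it for $j$, and put $\Pi=C_1|\la|\,(2^{j-J}\pi_{j-1}^\Sigma+\pi_{j-1}^{\pa\La})$. We have
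\[
X_{j-1}=\cL_jX_j+\big\{\cN_j(\hat U_j)-\cN_j(1_\La U_j)\big\}+\big\{\cN_j(1_\La U_j)-1_\La\cN_j(U_j)\big\},
\]
and we bound $[\,\cdot\,]^*$ at scale $\ell_{j-1}$ for each of the three terms.

The integral of $\|X_{j,y}\|^*$ over $B(x,\ell_{j-1})$ is at most $C_0$ times the integral of $[X_j]^*$ over $B(x,2\ell_{j-1})$. So by (\ref{linstar}) and (\ref{thin}), the first term is at most $C_0L^{-1/2}\Pi\le\frac14\Pi$.

To the second term we apply the starred form of (\ref{lip}), with $\de=C|\la|$ and $V=1_\La U_j$. Since $\langle X_j\rangle^*\le\Pi$, this term is at most $C|\la|\,\Pi$.

The third term vanishes at base points outside $\La$. At $x\in\La$ its norm is at most $C|\la|\,\langle1_{M\setminus\La}U_j\rangle^*(x)\le C|\la|^2\pi_{j-1}^{\pa\La}(x)$. So it also contributes at most $C|\la|\,\Pi$.

For small $\la$ the sum is at most $\frac12\Pi$, which proves (\ref{heal}) for $j-1$.

Thus $[\hat U_{j_0}-U_{j_0}](x)$ is uniformly $O(\la)$, and tends to zero locally uniformly as $J\to\infty$ and $\La\uparrow M$. Part C) of the proof of Theorem 1 applies to $\hat U_{j_0}$, because the integral over $x$ in (\ref{schw}) only requires bounds on the local averages. As $\La$ is bounded, it shows that $Z_{J,\La_\vep}\ne0$ and that (\ref{schw}) gives the connected moments of $\langle\cdot\rangle_{J,\La_\vep}$. These converge to the $S_n$ by (\ref{tree}) and dominated convergence. \qed

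\noindent{\it Proof of Theorem 2}: We begin with the free field; for static metrics this step is contained in [JaRi]. Let $f$ be supported in $M_+$, and put $u=Gf$ and $v=\vartheta u$. Then $\bar f=\Om(D+1)\bar u$, and $(D+1)v=0$ on $M_+$. The matrices $\Om\gamma(e_\mu)$ are symmetric and $\Om$ is skew. Green's formula therefore gives
\[
\E_G\big[\Theta\psi(f)\,\psi(f)\big]=\int_{M_+}\langle\Om(D+1)\bar u,v\rangle=\int_\Sigma\langle\Om\gamma(\nu)\bar u,\vartheta u\rangle=\int_\Sigma|u|^2\ge0 .
\]
Since $G$ is real and skew, and $\vartheta G\vartheta=-G$, the map $\Theta$ commutes with Wick ordering. In the form $\E_G[\Theta F\cdot F']$, Wick monomials of different degrees are orthogonal, and those of equal degree give Gram determinants of the positive form just computed. So $\E_G[\Theta F\cdot F]\ge0$ on $\mathcal A_+$.

Let $I_\pm$ be the integral of $U_{J,x}(\chi_J\psi)$ over $\La_\vep\cap M_\pm$. The operator $\chi_J$ has range $\vep$, so $I_+$ involves only fields in $M_+$. The bare constants are real, and the sign from $\vartheta\Om=-\Om\vartheta$ is compensated by the reversal of the order. Hence $\Theta I_+=I_-$, and
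\[
\E_G\big[\Theta F\cdot F\,e^{-I_--I_+}\big]=\E_G\big[\Theta(Fe^{-I_+})\cdot Fe^{-I_+}\big]\ge0 .
\]
Here $e^{-I_+}$ is approximated by elements of $\mathcal A_+$, using partial sums and Riemann sums; the Gram bound justifies the limit. Taking $F=1$ gives $Z_{J,\La_\vep}\ge0$. By Proposition 3, $Z_{J,\La_\vep}>0$ and the normalized expectations converge to $\langle\Theta F\cdot F\rangle_M$. \qed

Let $\mathcal H$ be the Hilbert space obtained from $\mathcal A_+$ and the form $(F|F')=\langle\Theta F\cdot F'\rangle_M$. The vacuum is the class of $1$.

\head{Corollary} {\it Let $\la>0$ be small.

\noindent
a) Let $M=\R\times\Sigma$, where $\Sigma$ is a line or a circle, carry a static metric $\beta(s)^2dt^2+ds^2$, with $\log\beta$ and all its derivatives bounded. Then the time translations act on $\mathcal H$ as $e^{-t\mathsf H}$, with $\mathsf H$ self-adjoint and nonnegative. The vacuum spans the kernel of $\mathsf H$ and is separated from the rest of the spectrum by a gap.

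\noindent
b) Let $M$ be a round sphere, reflected in its equator. Then the action of $so(3)$ continues to a unitary representation on $\mathcal H$ of the universal covering group of $SO_0(1,2)$, which fixes the vacuum.}

\ihead{Proof} a) The translations $\mathsf T_t$, $t\ge0$, form a symmetric, continuous semigroup on $\mathcal A_+$. By (\ref{main}), $(F|\mathsf T_tF)$ is bounded in $t$. Iterating Schwarz's inequality shows that the $\mathsf T_t$ are contractions, so $\mathsf T_t=e^{-t\mathsf H}$. If $\langle F\rangle_M=0$, then $(F|\mathsf T_tF)$ is a sum of products of connected functions, each product containing a factor which links $\Theta F$ with $\mathsf T_tF$. By (\ref{main}) it decays at least like $e^{-t\inf\beta/32}$. The spectral theorem gives the assertion.

b) Let $X_3$ generate the rotations around the polar axis, and $X_1,X_2$ those around two orthogonal equatorial axes. They act on $\mathcal A_+$ as derivations. Since $\vartheta$ commutes with $X_3$ and anticommutes with $X_1$ and $X_2$, the operators $iX_1,iX_2,X_3$ are skew-symmetric for $(\cdot|\cdot)$. They obey the commutation relations of $so(1,2)$. Finite sums of eigenvectors of $X_3$ in $\mathcal A_+$ form a dense invariant domain, and they are analytic vectors for $X_3$.

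For $F$ in this domain and $k=1,2$, the function $\varphi(t)=(F|e^{tX_k}F)$ is defined near $0$. The kernel $\varphi(s+t)=(e^{sX_k}F|e^{tX_k}F)$ is positive semidefinite. By Widder's theorem [Wid], a continuous function with this property is the two-sided Laplace transform of a positive measure, and so it is analytic. As $\|X_k^nF\|^2=\varphi^{(2n)}(0)$, the vector $F$ is analytic for $X_k$.

The theorem of [FSSS] states that a representation of a Lie algebra by skew-symmetric operators, on a dense invariant domain of vectors which are analytic for each element of a basis, integrates to a unitary representation of the simply connected group. This proves b). \qed

\appendix
\section{The one-loop coefficient}

We show that, for the flat trajectory with (\ref{rc}), the coefficient of $\la^2$ in $\la_j-\la_J$ is $(J-j)\log L+O(1)$, uniformly in $0\le j\le J$. Subtracting this from the same statement for $j=0$ gives the formula used after (\ref{inv}).

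We evaluate the quartic part of (\ref{eff}) on a constant field. By part B) of the proof of Proposition 1 we have $z_J=O(\la^2)$, and $\mu_j=\dot\mu_j\la+O(\la^2)$ with $\dot\mu_j$ uniformly bounded. At order $\la^2$ there are two contributions besides the bare coupling.

The first is the tree graph which joins a quartic vertex to the first order mass term $\la\dot\mu_j\ell_j^{-p}(\psi,\psi)$, tadpole included. Its line carries $\hat{\mathsf G}(0)=O(\ell_j^2)$, so its coefficient is $O(1)$.

The second is the one-loop graph. Put $s=(\psi,\psi)$ and $\mathsf P=\psi\psi^T\Om$, so that $\mathsf P^2=s\mathsf P$ and ${\rm tr}\,\mathsf P=-s$. The part of $(\psi+\eta,\psi+\eta)^2$ which is quadratic in $\eta$ is $(\eta,\mathsf M\eta)$, with $\mathsf M=2s+4\mathsf P$. The Gaussian integral over $\eta$ contributes $-\frac12{\rm Tr}\log(1+2c^\vep\mathsf G\mathsf M)$ to the effective interaction. The term of second order is, per unit volume,
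\[
(c^\vep)^2\int\frac{d^{2p}k}{(2\pi)^{2p}}\ {\rm tr}\big(\hat{\mathsf G}(k)\mathsf M\hat{\mathsf G}(k)\mathsf M\big).
\]
Let $f(k)=\chi^2(\vep\sqrt{k^2+1})-\chi^2(\ell_j\sqrt{k^2+1})$. In Model I, $\hat{\mathsf G}=f/(k^2+1)$ and
\[
{\rm tr}\,\mathsf M^2=(8N-16-16)\,s^2=8(N-4)\,s^2 .
\]
In Model II, $\hat{\mathsf G}=(1-i\gamma(k))f/(k^2+1)$. Since $\Om\gamma(k)$ is symmetric, $\mathsf P\gamma(k)\mathsf P=0$. Hence
\[
-{\rm tr}\big(\gamma(k)\mathsf M\gamma(k)\mathsf M\big)=-8(N-2)\,k^2s^2 ,
\]
and the remaining terms are odd in $k$ or have a bounded integral. Finally,
\[
\int\frac{d^4k}{(2\pi)^4}\frac{f^2}{(k^2+1)^2}=\frac1{8\pi^2}\log\frac{\ell_j}\vep+O(1),\qquad
\int\frac{d^2k}{(2\pi)^2}\frac{k^2f^2}{(k^2+1)^2}=\frac1{2\pi}\log\frac{\ell_j}\vep+O(1).
\]
So the graph equals $(c^\vep)^2\big(b\log(\ell_j/\vep)+O(1)\big)s^2$, with $b$ as in (\ref{b}). Since $c^\vep=\la/b+O(\la^2)$ and $s^2=b\,O_4$, the claim follows.

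\section*{References}
\begin{itemize}
\item[{[ADC]}] M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, Ann. of Math. {\bf 194} (2021) 163--235.
\item[{[Ba]}] R. Bauerschmidt, A simple method for finite range decomposition of quadratic forms and Gaussian fields, Probab. Theory Relat. Fields {\bf 157} (2013) 817--845.
\item[{[BDFT]}] I. Bailleul, N.V. Dang, L. Ferdinand and T.D. T\^o, $\Phi^4_3$ measures on compact Riemannian 3-manifolds, arXiv:2304.10185.
\item[{[BJM]}] J. Barata, C. J\"akel and J. Mund, Interacting quantum fields on de Sitter space, arXiv:1607.02265.
\item[{[BrFr]}] R. Brunetti and K. Fredenhagen, Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds, Commun. Math. Phys. {\bf 208} (2000) 623--661.
\item[{[Bun]}] T.S. Bunch, BPHZ renormalization of $\la\phi^4$ field theory in curved spacetime, Ann. Phys. {\bf 131} (1981) 118--148.
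\item[{[CGT]}] J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Diff. Geom. {\bf 17} (1982) 15--53.
\item[{[DDJ]}] P. Duch, W. Dybalski and A. Jahandideh, Stochastic quantization of two-dimensional $P(\Phi)$ quantum field theory, arXiv:2311.04137.
\item[{[Dim]}] J. Dimock, Markov quantum fields on a manifold, Rev. Math. Phys. {\bf 16} (2004) 243--255.
\item[{[DiRi]}] M. Disertori and V. Rivasseau, Continuous constructive fermionic renormalization, Ann. Henri Poincar\'e {\bf 1} (2000) 1--57.
\item[{[DiYu]}] J. Dimock and C. Yuan, Structural stability of the RG flow in the Gross--Neveu model, Ann. Henri Poincar\'e {\bf 25} (2024).
\item[{[Du]}] P. Duch, Construction of Gross--Neveu model using Polchinski flow equation, arXiv:2403.18562.
\item[{[FMRS]}] J. Feldman, J. Magnen, V. Rivasseau and R. S\'en\'eor, A renormalizable field theory: the massive Gross--Neveu model in two dimensions, Commun. Math. Phys. {\bf 103} (1986) 67--103.
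\item[{[FSSS]}] M. Flato, J. Simon, H. Snellman and D. Sternheimer, Simple facts about analytic vectors and integrability, Ann. Sci. \'Ec. Norm. Sup. {\bf 5} (1972) 423--434.
\item[{[GaKu]}] K. Gaw\c{e}dzki and A. Kupiainen, Gross--Neveu model through convergent perturbation expansions, Commun. Math. Phys. {\bf 102} (1985) 1--30.
\item[{[GMR]}] A. Giuliani, V. Mastropietro and S. Rychkov, Gentle introduction to rigorous Renormalization Group: a worked fermionic example, JHEP {\bf 01} (2021) 026.
\item[{[GRV]}] C. Guillarmou, R. Rhodes and V. Vargas, Polyakov's formulation of 2d bosonic string theory, Publ. Math. IH\'ES {\bf 130} (2019) 111--185.
\item[{[Ha]}] G.H. Hardy, {\it Divergent Series}, Oxford University Press, 1949.
\item[{[HoWa]}] S. Hollands and R.M. Wald, Existence of local covariant time ordered products of quantum fields in curved spacetime, Commun. Math. Phys. {\bf 231} (2002) 309--345.
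\item[{[KM]}] Ch. Kopper and V.F. M\"uller, Renormalization proof for massive $\varphi_4^4$ theory on Riemannian manifolds, Commun. Math. Phys. {\bf 275} (2007) 331--372, arXiv:math-ph/0609089.
\item[{[Les]}] A. Lesniewski, Effective action for the Yukawa$_2$ quantum field theory, Commun. Math. Phys. {\bf 108} (1987) 437--467.
\item[{[Lev]}] T. L\'evy, Yang--Mills measure on compact surfaces, Mem. Amer. Math. Soc. {\bf 166} (2003).
\item[{[L\"u]}] M. L\"uscher, Dimensional regularization in the presence of large background fields, Ann. Phys. {\bf 142} (1982) 359--392.
\item[{[Pol]}] J. Polchinski, Renormalization and effective Lagrangians, Nucl. Phys. {\bf B231} (1984) 269--295.
\item[{[Wid]}] D.V. Widder, Necessary and sufficient conditions for the representation of a function by a doubly infinite Laplace integral, Bull. Amer. Math. Soc. {\bf 40} (1934) 321--326.
\item[{[Wit]}] E. Witten, Why does quantum field theory in curved spacetime make sense? And what happens to the algebra of observables in the thermodynamic limit?, arXiv:2112.11614.
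\item[{[JaRi]}] A. Jaffe and G. Ritter, Reflection positivity and monotonicity, J. Math. Phys. {\bf 49} (2008) 052301.
\end{itemize}

\end{document}
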